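\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sgn}{sgn}

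\begin{document}

\title[Bin packing of random boxes]{Bin packing of random boxes: the exact order of the wasted volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n$ boxes in $\R^d$ whose side lengths are independent and uniform on $[0,1]$, to be packed into as few unit cubes as possible. The algorithm proposed in 1984 by Karp, Luby and Marchetti-Spaccamela leaves an expected empty volume $O(\sqrt n(\log n)^{3/4})$ if $d=2$ and $O(n^{1-1/d})$ if $d\geq 3$. We show that none of these rates is optimal, and we find the optimal one, up to constant factors, in every dimension. The expected waste of an optimal packing is of order $\sqrt n$ in the plane. For $d\geq 3$, it is of order $n^{1-2/D}$ with $D=d+d2^{d-1}/(2^d-1)$, which gives $n^{19/33}$ in dimension three. These rates are attained by arranging the boxes in pinwheels, whose empty volume is quadratic in the mismatch between the boxes.
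\end{abstract}

\maketitle

\section{Introduction}

Bin packing is one of the basic models in the probabilistic analysis of combinatorial optimization, see \cite{CL91,CJLS93} for surveys. For many laws of the items, the optimal number of bins is equivalent to the total size of the items, and the relevant quantity is then the \emph{waste}, that is the space left empty in the bins. In dimension one, the expected waste of an optimal packing of $n$ uniform items is of order $\sqrt n$ \cite{Kno81,Lue82}. The same order holds for uniform rectangles packed in an infinite strip \cite{CS93}. We are interested here in the packing of boxes into unit cubes of dimension $d\geq 2$. For this problem, the first order behavior of the optimum was described for a large class of laws by Rhee and Talagrand \cite{RT91}. The order of the waste has remained unknown, even for the uniform law.

The question goes back to Karp, Luby and Marchetti-Spaccamela \cite{KLM84}. Their algorithm tries to put one box in each of the $2^d$ corners of every bin, and they introduced the up-right matching problem in order to analyze it. The planar case of this matching problem was then solved by Shor \cite{Sho86}, Leighton and Shor \cite{LS89}, and Rhee and Talagrand \cite{RT88}. The resulting upper bounds on the expected waste, which are to our knowledge the best available, are of order
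\begin{equation}\label{eq:old}
\begin{cases}
n^{\frac12}(\log n)^{\frac34}&\text{ if } d=2,\\
n^{1-\frac1d}&\text{ if } d\geq 3.
\end{cases}
\end{equation}
They reflect the fact that a box is typically at distance $n^{-1/d}$ from the best complementary box in the sample, and that this mismatch is lost in every bin.

Our main result (Theorem \ref{thm:main}) states that the expected waste of an optimal packing is bounded from above and from below by constant multiples of
\begin{equation}\label{eq:rate}
a_n:=\begin{cases}
n^{\frac12}&\text{ if } d=2,\\
n^{1-\frac2D}&\text{ if } d\geq 3,
\end{cases}
\qquad\text{where}\quad D:=d+\frac{d\,2^{d-1}}{2^d-1}.
\end{equation}
As $D<2d$, this improves on \eqref{eq:old} by a power of $n$ for every $d\geq 3$. The exponents are $19/33$, $31/46$ and $173/235$ for $d=3,4,5$, instead of $2/3$, $3/4$ and $4/5$.

The gain comes from a second order cancellation. The four rectangles
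\begin{equation}\label{eq:pinwheel}
(0,a)\times(0,b+h),\quad (a,1)\times(0,b),\quad (a+h,1)\times(b,1),\quad (0,a+h)\times(b+h,1)
\end{equation}
form a pinwheel in the unit square. Their inner corners are at distance of order $h$ from each other, and yet the empty area is only $h^2$. Such arrangements exist in every dimension. Allowing a slack $h^2$ along each edge of the bin, a typical box belongs to about $(nh^D)^{2^d-1}$ of them, which explains the value of $D$. The lower bound makes this count rigorous. For the upper bound, all the boxes but a polynomially small fraction have to be partitioned into pinwheels, although a box only belongs to a bounded number of pinwheels of the optimal size.

We build this partition scale by scale. The boxes that are left over at one scale are covered at the next one with the help of an independent part of the sample, as in the iterative absorption method of design theory \cite{GKLO23}. At each scale, we first solve the linear problem in which signed weights are allowed, in the manner of \cite{GJ73,Wil73}. The signed solution becomes nonnegative once added to a background that is bounded from below. The same principle underlies the bounds on transport costs by negative Sobolev norms \cite{Pey18,AST19,Div22}. The weights are then rounded with the R\"odl nibble \cite{Rod85,PS89,Kah96}. The problem solved at one scale is a relative of the fractional decomposition of sparse random hypergraphs, see \cite{JS26}.

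Section \ref{sec:prelim} introduces the model and three auxiliary lemmas. The results are stated in Section \ref{sec:results} and proven in Section \ref{sec:proofs}. Section \ref{sec:variants} deals with rotations, non-uniform laws and guillotine packings. The auxiliary lemmas are proven in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{The packing model}

Fix $d\geq 2$ and let $r:=2^d$. A box of size $x\in[0,1]^d$ is a translate of $\prod_k(0,x_k)$, and $\vol(x):=\prod_kx_k$. A family of boxes fits in a bin if the boxes have pairwise disjoint translates in $[0,1]^d$. Let $X_1,X_2,\dots$ be i.i.d.\ uniform on $[0,1]^d$, and let $\OPT_n$ be the least number of bins needed for boxes of sizes $X_1,\dots,X_n$. The waste is
\[ W_n:=\OPT_n-\sum_{i=1}^n\vol(X_i),\qquad\text{so that}\qquad \E W_n=\E\,\OPT_n-\frac nr.\]
Adding, removing or replacing a box changes the optimum by at most $1$. In particular, the Efron--Stein inequality gives
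\begin{equation}\label{eq:var}
\Var(\OPT_n)\leq n/2.
\end{equation}
The constants hidden in $\lesssim$, $\gtrsim$ and $O(\cdot)$ depend only on $d$, unless other parameters are indicated.

\subsection{Configurations on the discrete cube}

Let $V:=\{0,1\}^d$ be the set of corners of the bin. For $v\in V$ and $1\leq k\leq d$, we let $v^k$ be the corner obtained by flipping the $k$th coordinate of $v$. The pairs $\{v,v^k\}$ are the edges of direction $k$, and $E$ is the set of all edges. We have $|E|=dr/2$ and
\[ D=d+\beta,\qquad\text{where}\quad\beta:=\frac{|E|}{r-1}\in(1,d).\]
Let $\ee(A)$ be the number of edges contained in $A\subset V$. The edge-isoperimetric inequality on the cube \cite{Har76} implies that $\ee(A)\leq\frac12|A|\log_2|A|$. As $a\mapsto a\log_2a/(a-1)$ is strictly increasing on $(1,\infty)$, there exists $\sigma=\sigma(d)>0$ with
\begin{equation}\label{eq:balanced}
\ee(A)\leq(\beta-\sigma)(|A|-1)\qquad\text{for } \emptyset\neq A\subsetneq V.
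\end{equation}

An element $t\in\R^E$ should be thought of as a cut point on every edge of the bin. We let $t_v\in\R^d$ be the vector with coordinates $t_{v,k}:=t_{\{v,v^k\}}$, which is the inner corner of the box placed at $v$. The translate of $t$ by $z\in\R^d$ is obtained by adding $z_k$ on all the edges of direction $k$.

A \emph{site} is a pair $(v,a)\in V\times\Z^d$, and $v$ is its \emph{type}. A \emph{configuration} is an element $\xi\in\Z^E$. Its sites are the $r$ pairs $(v,\xi_v)$, and $[\xi]$ is the indicator function of this set of sites. The \emph{load} of a finitely supported function $\omega:\Z^E\to\R$ is
\[\partial\omega:=\sum_\xi\omega(\xi)[\xi].\]
A \emph{slice} is a set of sites $S=\{(v,a):\ a_k=i\}$, where $v$, $k$ and $i$ are fixed. The opposite slice is $S^*:=\{(v^k,a):\ a_k=i\}$. Note that a load gives the same mass to $S$ and to $S^*$.

\begin{definition}[Admissible configuration]
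A configuration $t$ is admissible if, for all $u,v\in V$ that differ in at least two coordinates, there exists $k$ with $(v_k-u_k)(t_{v,k}-t_{u,k})\geq1$.
\end{definition}

This says that the boxes placed at non-adjacent corners are strictly separated, as in \eqref{eq:pinwheel}. The next lemma, proven in Appendix \ref{app:span}, shows that this constraint disappears when signed weights are allowed.

\begin{lemma}\label{lem:span}
There exists an admissible configuration $t^0$. Moreover, for every $t\in\Z^E$, the function $[t]$ is a finite linear combination of functions $[t']$ with $t'$ admissible.
\end{lemma}

Let $\rho_1:=1+2\|t^0\|_\infty$. By Lemma \ref{lem:span}, we may fix an integer $\rho\geq\max(\rho_1,2)$ and real numbers $c(t,t')$ such that, with $\TT$ the set of admissible configurations in $[-\rho,\rho]^E$,
\begin{equation}\label{eq:span}
[t]=\sum_{t'\in\TT}c(t,t')[t']\qquad\text{for all } t\in\Z^E\cap[-\rho_1,\rho_1]^E.
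\end{equation}
These objects depend only on $d$.

\subsection{Poisson processes and fractional matchings}

A Poisson process $P$ with intensity $\lambda$ on a finite set has independent Poisson$(\lambda(s))$ numbers of points at the elements $s$. Points located at the same element are regarded as distinct.

\begin{lemma}\label{lem:moments}
Let $P$ be a Poisson process on a finite set, and let $U=U(P)$ be bounded in absolute value by a polynomial in $|P|$. For every integer $p\geq1$, there is a constant $C_p$ depending only on $p$ with
\[\E|U-\E U|^{2p}\leq C_p\,\E\Big(\sum_{x\in P}\big(U(P)-U(P\setminus x)\big)^2\Big)^p.\]
\end{lemma}

Let $w$ be a nonnegative function on the $r$-element subsets of a finite set $\XX$. We write $w(x):=\sum_{Q\ni x}w(Q)$ and, for $x\neq x'$, $w(x,x'):=\sum_{Q\ni x,x'}w(Q)$.

\begin{lemma}[Rounding]\label{lem:round}
For all $\eps,\gamma>0$, there exist $\delta,\Lambda_0>0$ with the following property. Assume that $w(x)\leq1$ and $w(x,x')\leq\delta$ for all $x\neq x'$. Let $\Lambda\geq\Lambda_0$ and let $\mathcal S$ be a family of subsets of $\XX$, each of size at most $\Lambda$, with $|\XX|+|\mathcal S|\leq\Lambda^\gamma$. Then, there are pairwise disjoint sets of positive weight that cover at least $\sum_{x\in S}w(x)-\eps\Lambda$ elements of each $S\in\mathcal S$.
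\end{lemma}

This is a variant of theorems of Kahn \cite{Kah96} and of Alon and Yuster \cite{AY05}. To avoid logarithmic losses, we need $\delta$ to be independent of $|\XX|$ and $|\mathcal S|$. We therefore prove it, together with Lemma \ref{lem:moments}, in Appendix \ref{app:round}.

\section{The waste of an optimal packing}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $a_n$ be defined by \eqref{eq:rate}. For $n$ large enough,
\begin{enumerate}[label=(\roman*)]
\item\label{it:upper} $\E W_n\lesssim a_n$,
\item\label{it:lower} $\E W_n\gtrsim a_n$.
\end{enumerate}
\end{theorem}

\begin{remark}
We have $D=10/3<4$ if $d=2$ and $D\geq33/7>4$ if $d\geq3$. Hence $a_n=\max(n^{1/2},n^{1-2/D})$ in all cases. For $d\geq3$, it follows from \eqref{eq:var} that $W_n/\E W_n\to1$ in probability.
\end{remark}

The upper bound is obtained by iterating a statement about one block at one scale, which we now describe. Let $q\geq1$ be an integer and let $N>0$. In the application, the pinwheels have size $1/q$, and a site records the inner corner of a box with precision $1/q^2$. Let
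\[\CC:=\{\xi\in\Z^E:\ \lfloor\xi/q\rfloor\in\TT\},\qquad\lambda:=\partial\big(Nq^{-|E|}\ones_\CC\big),\qquad R:=Nq^{-\beta}.\]
Explicitly,
\begin{equation}\label{eq:lambda}
\lambda(v,a)=Nq^{-d}\,\#\{t\in\TT:\ t_v=\lfloor a/q\rfloor\}.
\end{equation}
In particular, $\lambda\geq Nq^{-d}$ on its support, this support meets $O(q)$ slices, and $\lambda(S)\leq|\TT|N/q$ for every slice $S$.

Let $P$ be a Poisson process with intensity $\lambda$, whose points are called \emph{fresh items}. Let $L$ be a deterministic finite family of \emph{old items}, located at sites of $V\times[-q,2q)^d$. We write $L(S)$ for the number of old items in a set of sites $S$. A \emph{cluster} is a set of $r$ items, at most one of them being old, which occupy the $r$ sites of some $\xi\in\CC$. Given $\eta_0,\kappa\in(0,1)$, we consider the following conditions.
\begin{itemize}
\item \textbf{Condition $A$:} $L(S)\leq\eta_0N/q$ for every slice $S$.
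\item \textbf{Condition $B$:} $|L(S)-L(S^*)|\leq\kappa N/q$ for every slice $S$.
\item \textbf{Condition $C$:} for all $v\in V$, $I\subset\{1,\dots,d\}$ and $\alpha\in\Z^I$,
\[L\big(\{(v,a):\ a_k=\alpha_k\text{ for }k\in I\}\big)\leq\kappa R\,(1+Nq^{\sigma-|I|}).\]
\end{itemize}

\begin{theorem}\label{thm:block}
There exists $\eta_0=\eta_0(d)\in(0,1)$ such that, for every $\eta>0$, there exist $\kappa\in(0,1)$ and $q_0$ with the following property. Assume that $q\geq q_0$, that $R\geq1/\kappa$, and that $L$ satisfies Conditions $A$, $B$ and $C$. Then, with probability at least $1-q^{-d-1}$, there is a family of pairwise disjoint clusters that leaves at most $\eta N/q$ items, old or fresh, uncovered in each slice.
\end{theorem}

The point is that $\eta$ may be much smaller than $\eta_0$, so that the uncovered items satisfy Condition $A$ at the next scale. The two other conditions are inherited from the sample, whatever the clusters that were selected.

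\section{Proofs of the main theorems}\label{sec:proofs}

We prove Theorem \ref{thm:block} in two steps. We first replace the fresh items by their intensity, which gives a linear problem, and we then control the fluctuations.

\subsection{The linear problem}

Let $o\in L$ be an old item located at $(v,a)$. Let $t$ be the translate of $t^0$ with $t_v=\lfloor a/q\rfloor$. It is admissible and lies in $[-\rho_1,\rho_1]^E$. We let $\omega_o$ be the uniform probability on the $q^{|E|-d}$ configurations $\xi\in\CC$ with $\lfloor\xi/q\rfloor=t$ and $\xi_v=a$. Covering the old items with these weights puts on the other items the load
\[g:=\sum_{o\in L}\partial\omega_o-L.\]

\begin{proposition}\label{prop:linear}
If $\eta_0=\eta_0(d)$ is small enough, and if Conditions $A$ and $B$ hold, then there exists $\omega:\CC\to[0,2Nq^{-|E|}]$ with $\|\partial\omega+g-\lambda\|_\infty\lesssim\kappa Nq^{-d}$.
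\end{proposition}

\begin{proof}
Consider the contribution to $g(u,a')$ of an old item located at $(v,a)$. It is $0$ if $u=v$, at most $q^{1-d}\ones\{a_k=a'_k\}$ if $u=v^k$, and at most $q^{-d}$ otherwise. By Condition $A$, there are at most $3\eta_0N$ old items of each type, and
\[0\leq g\lesssim\eta_0Nq^{-d}.\]
The function $g$ is supported on $V\times J^d$, where $J:=\Z\cap[-\rho_1q,(\rho_1+1)q)$. Let $\bar g_v$ be the mean of $g(v,\cdot)$ on $J^d$. For $e=\{v,v^k\}$ and $i\in J$, let $g_{v,e}(i)$ be its mean on $\{a\in J^d:\ a_k=i\}$. As $g+L$ is a load, Condition $B$ gives $|g_{u,e}-g_{v,e}|\leq\kappa Nq^{-d}$ for $e=\{u,v\}$. Hence, all the $\bar g_v$ are within $d\kappa Nq^{-d}$ of $\bar g:=\bar g_0$. For each edge $e$, choose an endpoint $v$ and let $h_e:=g_{v,e}$. Define
\[G(\xi):=\bar g+\sum_{v\in V}\big(g(v,\xi_v)-\bar g\big)-\sum_{e\in E}\big(h_e(\xi_e)-\bar g\big),\qquad\xi\in J^E.\]
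Let us average $G$ over the $\xi\in J^E$ with $\xi_u=a$. Up to errors $O(\kappa Nq^{-d})$, the term of a neighbor $v$ of $u$ cancels the term of the edge $\{u,v\}$, while the terms of the other vertices $v\neq u$ and of the other edges vanish. The average is therefore $g(u,a)+O(\kappa Nq^{-d})$. In other words, $\omega':=|J|^{d-|E|}G$ satisfies
\[\|\partial\omega'-g\|_\infty\lesssim\kappa Nq^{-d}\qquad\text{and}\qquad\|\omega'\|_\infty\lesssim\eta_0Nq^{-|E|}.\]

It remains to move $\omega'$ to $\CC$. Let $\alpha\in\{0,\dots,q-1\}^E$. Pushing \eqref{eq:span} forward by $(v,z)\mapsto(v,qz+\alpha_v)$ gives $[qt+\alpha]=\sum_{t'\in\TT}c(t,t')[qt'+\alpha]$. Thus, the function defined on $\CC$ by
\[\omega''(qt'+\alpha):=\sum_{t\in\Z^E\cap[-\rho_1,\rho_1]^E}c(t,t')\,\omega'(qt+\alpha)\]
has the same load as $\omega'$. We have $\|\omega''\|_\infty\leq Nq^{-|E|}$ if $\eta_0$ is small enough, and $\omega:=Nq^{-|E|}-\omega''$ has the required properties.
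\end{proof}

\subsection{Fluctuations of the weights}

The constant $\eta_0$ is now fixed. We identify a slice with the set of items that it contains.

\begin{proposition}\label{prop:fluct}
Assume that $R\geq1/\kappa$ and that Conditions $A$, $B$ and $C$ hold. With probability $1-O_\kappa(q^{-d-2})$, there is a nonnegative function $w'$ on the clusters such that $w'(x)\leq1$ and $w'(x,x')\leq\sqrt\kappa$ for all items $x\neq x'$, and such that, for every slice $S$,
\[U_S:=\sum_{x\in S}(1-w'(x))\lesssim\sqrt\kappa\,N/q.\]
\end{proposition}

\begin{proof}
For a fresh item $x$, write $\lambda(x)$ for the intensity at its site. We give a cluster $Q$ with configuration $\xi$ the weight
\[w(Q):=\frac{\omega(\xi)}{\prod_{x\in Q}\lambda(x)}\ \text{ if $Q$ has no old item},\qquad w(Q):=\frac{\omega_o(\xi)}{\prod_{x\in Q\setminus o}\lambda(x)}\ \text{ if $o\in Q$ is old}.\]
We will add to $P$ some deterministic fresh items, located in the support of $\lambda$, that we call \emph{planted}.

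\medskip
\emph{Step 1: extensions.} Let $F$ be a nonempty set of old or planted items. Let $\ext(F)$ be the expected total weight of the clusters obtained by completing $F$ with items of $P$, and define $\Ext(F)$ likewise with items of $P\cup L$. Then,
\[\Ext(F)=\ext(F)+\sum_{o\in L\setminus F}\ext(F\cup o).\]
These quantities vanish unless the items of $F$ have distinct types and at most one of them is old. In that case, by independence of the numbers of items at distinct sites,
\begin{equation}\label{eq:ext}
\ext(F)=\frac{\sum_\xi\omega(\xi)}{\prod_{x\in F}\lambda(x)}\ \text{ if $F$ has no old item},\qquad\ext(F)=\frac{\sum_\xi\omega_o(\xi)}{\prod_{x\in F\setminus o}\lambda(x)}\ \text{ if $o\in F$},
\end{equation}
where the sums run over the configurations whose sites include those of $F$. We claim that
\begin{equation}\label{eq:Ext}
\Ext(F)=1+O(\kappa)\ \text{ if }|F|=1,\qquad\Ext(F)\lesssim\kappa\ \text{ if }|F|\geq2.
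\end{equation}
Indeed, $\Ext(\{x\})$ is equal to $1$ if $x$ is old, and to $(\partial\omega+g)(x)/\lambda(x)$ if $x$ is planted. The first claim then follows from Proposition \ref{prop:linear}.

Let now $|F|\geq2$, and let $A$ be the set of types of $F$. The items of $F$ prescribe $d|A|-\ee(A)$ coordinates of $\xi$, and each of the other coordinates takes $O(q)$ values. In both cases of \eqref{eq:ext}, this gives
\[\ext(F)\lesssim\frac1{\mu(A)},\qquad\text{where}\quad\mu(A):=N^{|A|-1}q^{-\ee(A)}.\]
We have $\mu(V)=R^{r-1}\geq R$, and $\mu(A)\geq Rq^\sigma$ if $A\neq V$ by \eqref{eq:balanced}. So $\ext(F)\lesssim\kappa$. Next, let $v\notin A$ and $I:=\{k:\ v^k\in A\}$, so that $\mu(A\cup v)=\mu(A)Nq^{-|I|}$. If an old item $o$ of type $v$ satisfies $\ext(F\cup o)>0$, then its coordinates in $I$ are prescribed by $F$. By Condition $C$, these items contribute to $\Ext(F)$ at most a constant times
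\[\frac{\kappa R(1+Nq^{\sigma-|I|})}{\mu(A\cup v)}=\frac{\kappa R}{\mu(A\cup v)}+\frac{\kappa Rq^\sigma}{\mu(A)}\leq2\kappa.\]
This proves \eqref{eq:Ext}.

\medskip
\emph{Step 2: moments.} Write $\E_Z$ for the expectation when a finite set $Z$ of items is planted. In this step, constants may depend on $|Z|$. Let $x\neq x'$ be in $Z\cup L$. Sorting the clusters according to their intersection with $Z$, we obtain from \eqref{eq:Ext} that
\begin{equation}\label{eq:first}
\E_Zw(x)=1+O(\kappa),\qquad\E_Zw(x,x')\lesssim\kappa.
\end{equation}
Let $H(Q)\geq0$ be a function of a cluster $Q$ and of the set of all items. By the multivariate Mecke formula \cite[Theorem 4.4]{LP17}, the expectation of a sum over tuples of distinct points of $P$ is computed by planting the tuple and summing over its locations against $\lambda$. Hence,
\begin{equation}\label{eq:mecke}
\E_Z\sum_{Q\ni x}w(Q)H(Q)=\E_Z[w(x)]\cdot\big\langle\E_{Z\cup Q}H(Q)\big\rangle.
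\end{equation}
Here $\langle\cdot\rangle$ is an average over the possible clusters $Q\ni x$, and $\E_{Z\cup Q}$ means that the items of $Q$ outside $Z\cup L$ are planted as well. Taking $H=w(x)^{p-1}$, an induction on $p$ gives
\begin{equation}\label{eq:all}
\E_Zw(x)^p=1+O_p(\kappa)\ \text{ for all }p\geq1,\qquad\text{and so}\qquad\E_Z|w(x)-1|\lesssim\sqrt\kappa.
\end{equation}

\medskip
\emph{Step 3: truncation.} Let $w'(Q):=\phi(Q)w(Q)$, where
\[\frac1{\phi(Q)}:=\max\Big(1,\ \max_{x\in Q}w(x),\ \kappa^{-1/2}\max_{x\neq x'\in Q}w(x,x')\Big).\]
By construction, $w'(x)\leq1$ and $w'(x,x')\leq\sqrt\kappa$. Also,
\[1-\phi(Q)\leq\sum_{x\in Q}|w(x)-1|+\kappa^{-1/2}\sum_{x\neq x'\in Q}w(x,x').\]
We use \eqref{eq:mecke} with $H=1-\phi$, together with \eqref{eq:first} and \eqref{eq:all}. This shows that $1-w'(x)$ has expectation $O(\sqrt\kappa)$, both for an old item $x$ and for a single planted item $x$. By the Mecke formula again,
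\begin{equation}\label{eq:meanU}
\E U_S\lesssim\sqrt\kappa\,(L(S)+\lambda(S))\lesssim\sqrt\kappa\,N/q.
\end{equation}

\medskip
\emph{Step 4: concentration.} A cluster has at most one item in $S$, so that $U_S=|S|-\sum_{Q\cap S\neq\emptyset}w'(Q)$. Let us delete a fresh item $\tilde x$. For $x,x'\neq\tilde x$, both $w(x)$ and $w(x,x')$ decrease by at most $w(x,\tilde x)$. Therefore, $U_S$ changes by at most
\[b(\tilde x):=\ones\{\tilde x\in S\}+\sum_{Q\cap S\neq\emptyset}w(Q)\Big(\ones\{\tilde x\in Q\}+\kappa^{-1/2}\sum_{x\in Q\setminus\tilde x}w(x,\tilde x)\Big).\]
Let $\Gamma:=1+\max_xw(x)$. As $\sum_{x'\neq x}w(x,x')\leq r\Gamma$ for all $x$, we have $\max b(\tilde x)=O_\kappa(\Gamma^2)$ and $\sum b(\tilde x)=O_\kappa(|S|\Gamma^2)$. Hence, $\sum b(\tilde x)^2=O_\kappa(|S|\Gamma^4)$. Bounding a maximum by a sum, \eqref{eq:all} gives $\E\Gamma^{8p}=O_p(N)$. Also, $\E|S|^{2p}=O_p((N/q)^{2p})$. Lemma \ref{lem:moments} and the inequalities of Cauchy--Schwarz and Markov then yield
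\[\P\big(|U_S-\E U_S|>\sqrt\kappa\,N/q\big)=O_{\kappa,p}\big(N(N/q)^{-p}\big).\]
As $N\geq q^\beta$, we have $N/q\geq N^{1-1/\beta}$. For $p=p(d)$ large enough, the probability is thus $O_\kappa(q^{-d-3})$. We conclude with \eqref{eq:meanU} and a union bound over the $O(q)$ slices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:block}}

Let $C_0:=2|\TT|+1$ and $\Lambda:=C_0N/q\geq q^{\beta-1}$. By Chernoff's bound, every slice contains at most $\Lambda$ items with probability $1-O(qe^{-q^{\beta-1}/3})$. For $q$ large, the number of items plus the number of nonempty slices is then at most $\Lambda^\gamma$, where $\gamma:=2+1/(\beta-1)$. Let $\delta$ be given by Lemma \ref{lem:round} for this $\gamma$ and for $\eps:=\eta/(2C_0)$. Choose $\kappa\leq\delta^2$ so small that Proposition \ref{prop:fluct} gives $U_S\leq\eta N/(2q)$. If $q_0$ is large enough, then Lemma \ref{lem:round} applies to $w'$ and these bounds hold with probability at least $1-q^{-d-1}$. We obtain disjoint clusters that leave at most $U_S+\eps\Lambda\leq\eta N/q$ items uncovered in each slice $S$.\qed

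\subsection{Proof of Theorem \ref{thm:main}\ref{it:upper}}\label{sec:upper}

We first generate abstract items and partition most of them into clusters. We then couple the items with uniform boxes, in such a way that every cluster gives a bin.

\medskip
\emph{Step 1: scales and blocks.} Let $\eta:=\eta_0\rho^{-d-1}$, and let $\kappa$, $q_0$ be given by Theorem \ref{thm:block}. Fix $K_0\geq3^d/\kappa$ with $\sigma\kappa K_0^2\geq2d+1$. Let $q_{\min}\geq\max(q_0,4\rho)$ be a large power of $\rho$, chosen in Step 2. All these constants depend only on $d$. The \emph{scales} are the powers $q$ of $\rho$ between $q_{\min}$ and some $q_{\max}$. We let
\[N_q:=K\sqrt n\,q^{D/2-d},\qquad n_q:=r|\TT|q^dN_q=r|\TT|K\sqrt n\,q^{D/2},\]
where $K$ is determined by $\sum_qn_q=n$. We take for $q_{\max}$ the largest power of $\rho$ for which $K\geq K_0$, which exists for $n$ large. An additional scale multiplies $\sum_qq^{D/2}$ by at most $1+\rho^{D/2}$, so that $K\lesssim1$. From $n_q\leq n$, we get $q_{\max}\leq n^{1/D}$ and, with $R_q:=N_qq^{-\beta}=K\sqrt n\,q^{-D/2}$,
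\begin{equation}\label{eq:param}
R_q\geq K^2\geq1/\kappa,\qquad R_qN_q=K^2nq^{-d}.
\end{equation}
As $D<4$ for $d=2$ and $D>4$ for $d\geq3$, we also have
\begin{equation}\label{eq:cost}
\sum_qn_qq^{-2}\lesssim\sqrt n\sum_qq^{D/2-2}\lesssim a_n.
\end{equation}

A \emph{block} is a pair $(q,z)$, with $q$ a scale and $z\in\{0,\dots,q-1\}^d$. If $q<q_{\max}$, its children are the $\rho^d$ blocks $(\rho q,z')$ with $\lfloor z'/\rho\rfloor=z$. Independently for each scale $q$, we create a Poisson$(n_q)$ number of i.i.d.\ items as follows. Draw $z\in\{0,\dots,q-1\}^d$, $v\in V$, $t\in\TT$ and $\Theta\in[0,1)^d$ uniformly and independently. The item is fresh in the block $(q,z)$, its type is $v$, and its \emph{apex} is
\[y:=(z+\Theta+t_v)/q.\]
As $(z+\Theta)/q$ is uniform on $[0,1)^d$ and independent of $(v,t)$, the apexes of all the items form a Poisson process on $\R^d$ with intensity at most $n$.

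In the block $(q,z)$, we give an item of type $v$ and apex $y$ the site $(v,\lfloor q^2y\rfloor-qz)$. The fresh items of the block then form a Poisson process with intensity \eqref{eq:lambda}, where $N=N_q$. Their apexes lie in $(z+[-\rho,\rho+1)^d)/q$. For a child $(\rho q,z')$, we have
\[\frac{z'+[-\rho,\rho+1)^d}{\rho q}\subset\frac{z+[-1,2)^d}{q}.\]
Let $O$ be the set of items created in the strict descendants of $(q,z)$. By induction, their apexes lie in $(z+[-1,2)^d)/q$, so that their sites lie in $V\times[-q,2q)^d$.

\medskip
\emph{Step 2: construction of the clusters.} We treat the blocks from the scale $q_{\max}$ down to the scale $q_{\min}$. The set $L\subset O$ of old items of a block consists of the items left uncovered by its children, and is empty at the scale $q_{\max}$. The block \emph{succeeds} if there are disjoint clusters that leave at most $\eta N_q/q$ items uncovered in each slice. In that case, we select such a family by a fixed rule. Otherwise, we select no cluster. Fix a block $(q,z)$, write $N=N_q$ and $R=R_q$, and let us check the three conditions.

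A slice at scale $q$ corresponds to $\rho^2$ slices in each of the $\rho^d$ children. Also, $N_{\rho q}\leq N$ as $D<2d$. If the children succeed, then $L(S)\leq\rho^{d+2}\eta N/(\rho q)=\eta_0N/q$, which is Condition $A$.

In a cluster selected at a scale $q'>q$, the items of types $v$ and $v^k$ have the same value of $\lfloor q'^2y_k\rfloor$, and thus of $\lfloor q^2y_k\rfloor$. This gives the conservation law
\[L(S)-L(S^*)=O(S)-O(S^*).\]
As $t_{v,k}=t_{v^k,k}$, the Poisson variables $O(S)$ and $O(S^*)$ have the same mean $m\leq3^dnq^{-d-1}$. By \eqref{eq:param} and the choice of $K_0$, the number $s:=\kappa N/(2q)$ satisfies $s\geq q^{\beta-1}$ and $s^2\geq mq^{\beta-1}$. By Bernstein's inequality, each of the two variables deviates from $m$ by more than $s$ with probability at most $2e^{-q^{\beta-1}/3}$. Condition $B$ therefore fails with probability $O(q^{-d-1})$.

Finally, the number of items of $O$ in one of the $O(q^d)$ sets relevant to Condition $C$ is a Poisson variable with mean $m\leq3^dnq^{-d-|I|}=3^dK^{-2}RNq^{-|I|}$. The threshold $s:=\kappa R(1+Nq^{\sigma-|I|})$ satisfies $s\geq eq^\sigma m$ and $s\geq\kappa K_0^2$. It is exceeded with probability at most $(em/s)^s\leq q^{-2d-1}$. As $L\subset O$, Condition $C$ fails with probability $O(q^{-d-1})$.

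The fresh items of the block are independent of its strict descendants. By Theorem \ref{thm:block}, the probability that the block fails while its children succeed is $O(q^{-d-1})$. There are $q^d$ blocks at scale $q$, so that some block fails with probability $O(1/q_{\min})$. We fix $q_{\min}$ so that this is at most $1/4$. When all the blocks succeed, the number of items that belong to no selected cluster is $O(q_{\min}^dN_{q_{\min}})=O(\sqrt n)$.

\medskip
\emph{Step 3: coupling with uniform boxes.} Consider an item created at scale $q$. Its \emph{nominal size} $\ell\in\R^d$ is given by $\ell_k:=y_k$ if $v_k=0$ and $\ell_k:=1-y_k$ if $v_k=1$. We have $\ell=Y+\zeta/q$, where $\zeta_k:=(-1)^{v_k}t_{v,k}$, and $Y$ is uniform on $[0,1]^d$ and independent of $\zeta$. Each $\zeta_k$ has a symmetric law, as replacing $v$ by $v^k$ changes its sign. We fold $\ell$ into $[0,1]^d$ by applying $\varphi(s):=\mathrm{dist}(s,2\Z)$ to each coordinate.

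For $|s|\leq\rho/q$, let $\psi_s$ be the density of $\varphi(Y_1+s)$. We have $\psi_s=1$ on $[\rho/q,1-\rho/q]$ and $\psi_s+\psi_{-s}=2$ on $[0,1]$. The density of $\varphi(\ell)$ at $x$ is $\E\prod_k\psi_{\zeta_k/q}(x_k)$. It is thus equal to $1$, unless at least two coordinates of $x$ are outside $[\rho/q,1-\rho/q]$. Such points $x$ form a set of volume $O(q^{-2})$. Hence, the law of $\varphi(\ell)$ is at total variation distance $O(q^{-2})$ from the uniform law, and so is the law of $\varphi(\ell)-q^{-2}(1,\dots,1)$. Independently for each item, we may then define a size $X$, uniform on $[0,1]^d$, such that
\begin{equation}\label{eq:coupling}
X=\varphi(\ell)-q^{-2}(1,\dots,1)
\end{equation}
with probability $1-O(q^{-2})$. The sizes of all the items form a Poisson process with intensity $n$ on $[0,1]^d$. We identify it with $\{X_1,\dots,X_\nu\}$, where $\nu$ is a Poisson$(n)$ variable independent of $(X_i)_{i\geq1}$.

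\medskip
\emph{Step 4: the packing.} An item for which \eqref{eq:coupling} fails gets its own bin. Among the other items, call \emph{thin} those with $\ell_k<0$ for some $k$. This happens with probability $O(1/q)$, and implies that the $k$th side is at most $\rho/q$. For each $k$, we stack the corresponding thin items along the $k$th axis, and we open a new bin whenever the next one does not fit. This uses at most one bin more than twice their total thickness. By \eqref{eq:cost}, the number $B$ of bins used for these two kinds of items satisfies $\E B\lesssim a_n$.

The remaining items are \emph{regular}. As $\varphi(s)\leq s$ for $s\geq0$, the $k$th side of a regular item created at scale $q$ is at most $\ell_k-q^{-2}$. We claim that the regular items of a cluster selected at scale $q$ fit in one bin, each being pushed into the corner given by its type. Consider two of them, with types $u,v$ and nominal sizes $\ell^u,\ell^v$. It suffices to find $k$ with $u_k\neq v_k$ such that their $k$th sides sum to at most $1$.
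\begin{itemize}
\item If $u$ and $v$ are not adjacent, then, up to exchanging them, admissibility gives $k$ with $u_k=0$, $v_k=1$ and $y^u_k<y^v_k$. So $\ell^u_k+\ell^v_k<1$.
\item If $u=v^k$, then $|y^u_k-y^v_k|\leq q^{-2}$, so that $\ell^u_k+\ell^v_k\leq1+q^{-2}$. One of the two items is fresh, and its $k$th side is smaller than the nominal one by at least $q^{-2}$.
\end{itemize}
This proves the claim. The regular items that belong to no cluster get their own bins.

There are at most $\nu/r$ clusters. When all the blocks succeed, we obtain
\[\OPT_n\leq\OPT_\nu+|\nu-n|\leq\frac nr+2|\nu-n|+B+O(\sqrt n).\]
By Markov's inequality, $\OPT_n\leq n/r+O(a_n)$ with probability at least $1/2$. Together with \eqref{eq:var}, this gives $\E\,\OPT_n\leq n/r+O(a_n)$.\qed

\subsection{Proof of Theorem \ref{thm:main}\ref{it:lower}}\label{sec:lower}

Two boxes whose sides are all larger than $1/2$ cannot share a bin. So $\OPT_n$ is at least the number of such boxes, and also at least the total volume. Both have expectation $n/r$. As $\max(a,b)=(a+b+|a-b|)/2$, the central limit theorem gives
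\[\E W_n\geq\frac12\,\E\Big|\sum_{i=1}^n\big(\vol(X_i)-\ones\{X_i\in(1/2,1]^d\}\big)\Big|\gtrsim\sqrt n.\]
We now assume that $d\geq3$. A two-dimensional face of the cube $V$ has two pairs of parallel edges, that we denote by $e_0,e_1$ and $f_0,f_1$. The next lemma is proven in Appendix \ref{app:volume}.

\begin{lemma}\label{lem:volume}
Let $d\geq3$ and $\delta>0$. The set of $t\in[0,1]^E$ such that $|t_{e_0}-t_{e_1}|\,|t_{f_0}-t_{f_1}|\leq\delta$ on every two-dimensional face has volume $O(\delta^{(|E|-d)/2})$.
\end{lemma}

Let $\tau:=1/(4dr(r+1))$, $\eps:=\tau/3$ and $0<\delta<\eps^d$. Call a box \emph{extreme} if it has a side outside $[\tau,1-\tau]$. The number $M$ of extreme boxes satisfies $\E M\leq2d\tau n$. Fix an optimal packing. Call a bin \emph{tight} if it contains no extreme box and if its empty volume is at most $\delta$. The number $T$ of tight bins is at least $\OPT_n-M-W_n/\delta$.

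In a tight bin, the open cube of side $\eps$ at each corner $v$ meets some box $B_v$. These $r$ boxes are distinct, as their sides are smaller than $1-2\eps$. Let $T'$ be the number of tight bins with exactly $r$ boxes. Then $n\geq rT'+(r+1)(T-T')$, so that
\begin{equation}\label{eq:manytight}
\E T'\geq(r+1)\Big(\frac nr-2d\tau n-\frac{\E W_n}\delta\Big)-n=\frac n{2r}-\frac{(r+1)\E W_n}\delta.
\end{equation}

Consider a tight bin with exactly $r$ boxes, and let $x_v$ be the size of $B_v$. Let $I_0:=(\eps,2\eps)$ and $I_1:=(1-2\eps,1-\eps)$. The projection of $B_v$ on the $j$th axis contains $I_{v_j}$ and does not meet $I_{1-v_j}$. Let $F$ be a face of $V$, with set of free directions $J$, and let $u\in F$. The region $\prod_{k\in J}[0,1]\times\prod_{j\notin J}I_{u_j}$ meets only the boxes $B_v$ with $v\in F$, and they cross it entirely in the directions $j\notin J$. As its empty volume is at most $\delta$,
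\begin{equation}\label{eq:face}
0\leq1-\sum_{v\in F}\prod_{k\in J}x_{v,k}\leq\delta\eps^{-d}.
\end{equation}
For an edge $e=\{v,v^k\}$ with $v_k=0$, let $t_e:=x_{v,k}$ and $s_e:=1-x_{v,k}-x_{v^k,k}$. The change of variables $(x_v)_{v\in V}\mapsto(t,s)$ preserves volume. Applied to an edge, \eqref{eq:face} gives $0\leq s_e\lesssim\delta$. On a two-dimensional face with suitably ordered edges, the sum in \eqref{eq:face} is then equal, up to $O(\delta)$, to
\[t_{e_0}t_{f_0}+(1-t_{e_0})t_{f_1}+t_{e_1}(1-t_{f_0})+(1-t_{e_1})(1-t_{f_1})=1+(t_{e_0}-t_{e_1})(t_{f_0}-t_{f_1}).\]
Therefore, $|t_{e_0}-t_{e_1}|\,|t_{f_0}-t_{f_1}|\lesssim\delta$. By Lemma \ref{lem:volume}, a given $r$-tuple of distinct boxes satisfies all these constraints with probability $O(\delta^{|E|+(|E|-d)/2})$. The exponent is equal to $D(r-1)/2$, so that
\begin{equation}\label{eq:fewtight}
\E T'\lesssim n\,(n\delta^{D/2})^{r-1}.
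\end{equation}
For $\delta=cn^{-2/D}$ with $c=c(d)$ small enough, we have $\E T'\leq n/(4r)$. Then, \eqref{eq:manytight} gives $\E W_n\geq n\delta/(4r(r+1))$.\qed

\section{Variants of the model}\label{sec:variants}

\subsection{Rotations and non-uniform laws}

Theorem \ref{thm:main} still holds if the sides of each box may be permuted before packing. The upper bound is immediate, and the only change in the lower bound is a factor $(d!)^r$ in \eqref{eq:fewtight}.

It also holds if the sides are i.i.d.\ with a density $f$ on $[0,1]$ that satisfies $f(x)=f(1-x)$ and $0<f_{\min}\leq f\leq f_{\max}$, with constants depending on $f_{\min}$ and $f_{\max}$. For the lower bound, it suffices to replace $\tau$ by $\tau/f_{\max}$. For the upper bound, we apply the quantile function of $f$ to the uniform sides of Section \ref{sec:upper}. This preserves the inequalities $x+x'\leq1$, and multiplies the thickness of a thin item by at most $1/f_{\min}$.

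\subsection{Guillotine packings}

A packing is guillotine if the boxes of each bin can be separated by successive axis-parallel cuts, each going through the whole current piece. For $d\geq3$, such packings cannot improve on \eqref{eq:old}. Indeed, \eqref{eq:manytight} also holds for an optimal guillotine packing and its waste. In a tight bin with $r$ boxes, some cut, orthogonal to an axis $k$, splits a piece into two pieces with one box each. Each of the two boxes fills its piece up to a volume $\delta$, so that their projections on every axis $j\neq k$ agree up to $O(\delta)$. For $\delta$ small, they are thus of the form $B_v$ and $B_{v^k}$, and their $k$th sides sum to $1-O(\delta)$ by \eqref{eq:face}. Counting such pairs gives $\E T'\lesssim n^2\delta^d$. Taking $\delta=cn^{-1/d}$, we find that the expected waste of the best guillotine packing is $\gtrsim n^{1-1/d}$.

\appendix

\section{Proof of Lemma \ref{lem:span}}\label{app:span}

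Let $M$ be the antisymmetric matrix with entries $M_{kj}:=\sgn(k-j)2^{k+j}$, $1\leq j,k\leq d$. As $(Mv)_k$ does not depend on $v_k$, the formula $t^0_v:=Mv$ defines a configuration. Let $z=v-u$ have at least two nonzero coordinates. The numbers
\[(v_k-u_k)(t^0_{v,k}-t^0_{u,k})=z_k(Mz)_k\]
are multiples of $8$, and their sum over $k$ is $0$. If $z_k\neq0$, then $(Mz)_k$ is a nonempty signed sum of distinct powers of $2$, and is thus nonzero. One of these numbers is therefore at least $8$. It follows that every configuration within distance $1$ of an integer translate of $t^0$, for the sup norm, is admissible.

By duality, it remains to show the following: if $f:V\times\Z^d\to\R$ is such that $F(t):=\sum_vf(v,t_v)$ vanishes on the admissible configurations, then $F=0$. Let $\nabla_e$ be the forward difference in the variable $t_e$, and let $e\neq e'$. If $e$ and $e'$ are disjoint, then $\nabla_e\nabla_{e'}F=0$. If they share a vertex $v$, then $\nabla_e\nabla_{e'}F(t)$ depends only on $t_v$. It can be evaluated at the translate of $t^0$ with the same $t_v$, and is again $0$. Hence, $\nabla_eF(t)$ depends only on $t_e$. Evaluating it at a translate of $t^0$ with the same $t_e$ shows that it vanishes. So $F$ is constant, equal to $F(t^0)=0$.\qed

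\section{Proofs of Lemma \ref{lem:moments} and Lemma \ref{lem:round}}\label{app:round}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
We use two classical inequalities, valid for any filtration $(\FF_i)$, any martingale differences $(d_i)$ and any random variables $(Y_i)$:
\[\Big\|\sum_id_i\Big\|_{2p}\leq C_p\Big\|\Big(\sum_id_i^2\Big)^{\frac12}\Big\|_{2p},\qquad\Big\|\Big(\sum_i\E[Y_i|\FF_i]^2\Big)^{\frac12}\Big\|_{2p}\leq C_p\Big\|\Big(\sum_iY_i^2\Big)^{\frac12}\Big\|_{2p}.\]
They are due to Burkholder \cite{Bur73} and Stein \cite[Chapter IV]{Ste70}. Color the points of $P$ independently and uniformly with $m$ colors. The color classes $P_1,\dots,P_m$ are independent. Let $\FF_i$ be generated by $P_1,\dots,P_i$, and let $Y_i:=U(P)-U(P\setminus P_i)$. As $U(P\setminus P_i)$ does not depend on $P_i$, the martingale $\E[U|\FF_i]$ has differences $\E[Y_i|\FF_i]-\E[Y_i|\FF_{i-1}]$. Hence, $\E|U-\E U|^{2p}\leq C'_p\,\E(\sum_iY_i^2)^p$. The sum $\sum_iY_i^2$ is bounded by a polynomial in $|P|$, uniformly in $m$. It is equal to the sum in the statement when all the colors are distinct. We let $m\to\infty$ and use dominated convergence.
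\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Call edges the sets $Q$ with $w(Q)>0$. For $\theta>0$, let $f_0:=1$ and $f_{i+1}:=f_i\exp(-\theta f_i^{r-1})$. This sequence decreases to $0$. Fix $\theta$ and then an integer $T$ such that $e^{-r\theta}(1-f_T)\geq1-\eps/4$.

For each round $i=0,\dots,T-1$, we independently put a Poisson$(\theta w(Q))$ number of marks on each edge $Q$, and a Poisson$(\theta(1-w(x))f_i^{r-1})$ number of marks on each element $x$. All the elements are initially alive. An edge \emph{fires} in round $i$ if it has a mark of this round and if all its elements are alive at the beginning of the round. An element dies in round $i$ if it has a mark of this round or if it belongs to an edge that fires. An edge that fires is \emph{selected} if no other edge meeting it has a mark of the same round. The selected edges are pairwise disjoint.

We claim that, for fixed $i$ and $s$, and for every set $F\subset\XX$ with $|F|\leq s$,
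\begin{equation}\label{eq:alive}
\P(F\text{ is alive at the beginning of round }i)=f_i^{|F|}+o(1),
\end{equation}
where $o(1)$ tends to $0$ with $\delta$, uniformly in $\XX$, $w$ and $F$. This is clear for $i=0$. Assume that it holds for some $i$ and all $s$. List the edges $Q_1,\dots,Q_Y$ that meet $F$, once for each of their marks of round $i$. The variable $Y$ is Poisson, with mean $\theta\sum_{x\in F}w(x)+o(1)$. With probability $1-o(1)$, each $Q_j$ meets $F$ in a single element, and the sets $Q_j\setminus F$ are pairwise disjoint. Indeed, the expected number of violations is at most
\[\theta\sum_{x\neq x'\in F}w(x,x')+\theta^2\sum_{x,x'\in F}\sum_{\tilde x\notin F}w(x,\tilde x)w(x',\tilde x)\leq s^2(\theta+r\theta^2)\delta.\]
Condition on such a list, which is independent of the previous rounds. For $Y$ fixed, inclusion-exclusion and the induction hypothesis show that $F$ is alive, while none of the sets $Q_j\setminus F$ is entirely alive, with probability $f_i^{|F|}(1-f_i^{r-1})^Y+o(1)$. As $Y$ has bounded mean, we may average over $Y$, and obtain $f_i^{|F|}\exp(-\theta f_i^{r-1}\sum_{x\in F}w(x))+o(1)$. Multiplying by the probability that the elements of $F$ have no mark of round $i$ gives $f_{i+1}^{|F|}+o(1)$. This proves \eqref{eq:alive}.

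With probability at least $\theta w(Q)e^{-r\theta}$, an edge $Q$ has exactly one mark of round $i$ and the other edges meeting it have none. Also, $\theta f_i^r\geq f_i-f_{i+1}$. By \eqref{eq:alive}, the edge $Q$ is therefore selected with probability at least
\[w(Q)e^{-r\theta}\sum_{i<T}\theta\big(f_i^r-o(1)\big)\geq(1-\eps/2)w(Q),\]
provided that $\delta$ is small enough. So the number $H_S$ of covered elements of $S\in\mathcal S$ satisfies $\E H_S\geq\sum_{x\in S}w(x)-\eps\Lambda/2$.

It remains to show that $H_S$ is concentrated. Below, $C$ depends on $r$, $\theta$ and $T$. Say that a mark touches $x$ if it is put on $x$ or on an edge containing $x$, and let $\Delta-1$ be the largest number of marks touching an element. The number of marks touching a given element is Poisson with mean at most $\theta T$, so that $\E\Delta^p\leq C_p|\XX|$ for all $p$. Whether $x$ is covered depends only on the marks that touch the elements within distance $T+1$ of $x$ in the hypergraph of marked edges. Hence, deleting a mark changes $H_S$ by at most $C\Delta^C$, and at most $C\Lambda\Delta^C$ marks have an effect. Lemma \ref{lem:moments}, applied to the Poisson process of the marks, gives
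\[\P(H_S<\E H_S-\eps\Lambda/2)\leq C_{p,\eps}|\XX|\Lambda^{-p}.\]
For $p>2\gamma$ and $\Lambda$ large, the sum of these probabilities over $S\in\mathcal S$ is smaller than $1$.
\end{proof}

\section{Proof of Lemma \ref{lem:volume}}\label{app:volume}

Let $G_k$ be the graph whose vertices are the edges of direction $k$, two of them being linked when they lie in a common two-dimensional face. It is a copy of the $(d-1)$-dimensional cube. Each two-dimensional face, with directions $j$ and $k$, gives a link $l$ of $G_j$ and a link $l^*$ of $G_k$. This partitions the links into pairs. For a link $l=\{e,e'\}$ and almost every $t$, define
\[m_l:=\big\lfloor\log_2(|t_e-t_{e'}|/\sqrt\delta)\big\rfloor.\]
If $t$ satisfies the constraints of the lemma, then $m$ is an integer point of the closed cone
\[\mathcal K:=\{m:\ m_l+m_{l^*}\leq0\text{ for all }l\}.\]
Let $\Phi(m)$ be the sum over $k$ of the minimal $m$-weight of a spanning tree of $G_k$. These trees have $|E|-d$ links in total. Integrating along them shows that the set of $t\in[0,1]^E$ with a given $m$ has volume $O(\delta^{(|E|-d)/2}2^{\Phi(m)})$. It is then enough to prove that $\Phi(m)\leq-c\|m\|$ on $\mathcal K$ for some $c>0$. As $\Phi$ is continuous and positively homogeneous, this amounts to $\Phi<0$ on $\mathcal K\setminus\{0\}$.

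By symmetry, all the links of $G_k$ belong to a uniform spanning tree with the same probability $\pi>0$, which does not depend on $k$. Hence, $\Phi(m)\leq\pi\sum_lm_l\leq0$ on $\mathcal K$. Assume that $\Phi(m)=0$. Then $m_l+m_{l^*}=0$ for all $l$, and all the spanning trees of $G_k$ have the same weight. Two adjacent links of $G_k$ lie on a common $4$-cycle, so that there are two spanning trees that differ only by the exchange of these links. Thus, $m$ is equal to a constant $c_k$ on $G_k$, and $c_j+c_k=0$ for all $j\neq k$. As $d\geq3$, this forces $m=0$.\qed

\end{document}
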